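\documentclass[11pt,leqno]{article}
\usepackage{amsfonts,latexsym,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ls}{\leqslant}
\newcommand{\gr}{\geqslant}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}

\begin{document}

\small

\title{\bf Weak and strong moments of log-concave random vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\footnotesize We prove the weak and strong moments conjecture: for every
log-concave random vector and every norm, the $p$-th moment of the norm is
equivalent, up to an absolute constant, to the sum of its mean and the weak
$p$-th moment. This extends Paouris' inequality from the Euclidean norm to all
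norms. The constant in front of the mean can be taken arbitrarily close to $1$,
and the estimate controls deviations on both sides. The proof rests on the
entropy form of the Brunn--Minkowski inequality.
\end{abstract}

\section{Introduction}

Throughout, $\langle\cdot,\cdot\rangle$ is the standard scalar product on $\R^n$,
$\|\cdot\|_2$ is the associated norm, and $|\cdot|$ stands for volume. A random
vector $X$ in $\R^n$ is log-concave if its law $\mu$ satisfies
$\mu((1-\lambda)A+\lambda B)\gr\mu(A)^{1-\lambda}\mu(B)^{\lambda}$ for all
non-empty compact sets $A,B$ and all $\lambda\in(0,1)$. The main example is a
point chosen uniformly from a convex body.

Let $\|\cdot\|$ be a norm on $\R^n$, with dual norm $\|\cdot\|_*$, and let
$p\gr1$. The strong $p$-th moment of $X$ is $(\E\|X\|^p)^{1/p}$, and its weak
$p$-th moment is
\begin{equation}
\sigma_p(X):=\sup_{\|t\|_*\ls1}\bigl(\E|\langle t,X\rangle|^p\bigr)^{1/p}.
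\end{equation}
The weak moment depends only on one-dimensional marginals. The strong moment is
clearly at least as large as both $\E\|X\|$ and $\sigma_p(X)$. Our aim is to show
that, for log-concave vectors, these two trivial lower bounds give its correct
order.

\medskip

Let us begin with the background. In \cite{GPV}, Giannopoulos, Paouris and
Vritsiou obtained the reverse Santal\'o inequality and the existence of
$M$-ellipsoids from the isotropic position, with little more than the
Brunn--Minkowski inequality. Their covering estimates are expressed through the
first of the parameters
\begin{equation}\label{Iq}
I_p(K,B)=\Bigl(\int_K\|x\|_B^p\,dx\Bigr)^{1/p},
\end{equation}
where $K$ is a convex body of volume $1$ and $B$ is a symmetric convex body. The
Euclidean side of this theory is now well understood. The hyperplane conjecture
was proved by Klartag and Lehec \cite{KL}, following work of Guan. The questions
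of \cite{GPV} on mean width and on regular $M$-positions are addressed in
\cite{BK}, \cite{Biz} and \cite{PP}. The Kannan--Lov\'asz--Simonovits (KLS)
conjecture has also been settled; see \cite{BKL} and \cite{BaKa}. Much less has
been known about the dependence of (\ref{Iq}) on $p$ when $B$ is an arbitrary
body.

For the Euclidean norm, the theorem of Paouris \cite{Pao}, in the formulation of
\cite{ALLOPT}, says that every log-concave random vector satisfies
\begin{equation}\label{WS}
\bigl(\E\|X\|^p\bigr)^{1/p}\ls C\bigl(\E\|X\|+\sigma_p(X)\bigr),\qquad p\gr1,
\end{equation}
with an absolute constant $C$. The weak and strong moments conjecture asserts
that (\ref{WS}) holds for every norm. It originates in the work of Lata\l a and
Wojtaszczyk \cite{LW} on the infimum convolution inequality, and it is stated in
this form by Lata\l a in \cite{Lat1}; see also \cite{Lat2} and \cite{BGVV}. It was
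verified in \cite{LW} for products of symmetric log-concave measures on the line
and for the uniform measures on $\ell_r^n$-balls. It was proved in \cite{Lat1} for
unconditional vectors, with a constant depending on the cotype of the norm.
Lata\l a and Strzelecka \cite{LS} established (\ref{WS}) with constant $Cr$ for
subspaces of $\ell_r$. For general norms, Lata\l a and Nayar \cite{LN} bounded the
strong moment by $C\sqrt{(n+p)/p}\,\sigma_p(X)$.

The recent dimension-free functional inequalities do not give (\ref{WS}), because
they see the norm only through its Euclidean Lipschitz constant. The KLS theorem
yields (\ref{WS}) with $p\,\sigma_2(X)$ in place of $\sigma_p(X)$. The logarithmic
Sobolev inequality of \cite{OAI} yields it with $\sqrt p$ times a subgaussian
constant. Both quantities can be much larger than $\sigma_p(X)$, which may even
remain bounded as $p$ grows.

Our first result confirms the conjecture.

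\begin{theorem}\label{main}
Let $X$ be a log-concave random vector in $\R^n$ and let $\|\cdot\|$ be any norm
on $\R^n$. For all $p\gr1$ and $\varepsilon\in(0,1]$,
\begin{equation}
\bigl(\E\|X\|^p\bigr)^{1/p}\ls(1+\varepsilon)\,\E\|X\|+\frac{C}{\varepsilon}\,\sigma_p(X),
\end{equation}
where $C>0$ is an absolute constant.
\end{theorem}

This is a consequence of a two-sided estimate.

\begin{theorem}\label{two-sided}
Under the same assumptions,
\begin{equation}\label{two-sided1}
\bigl(\E\bigl|\,\|X\|-\E\|X\|\,\bigr|^p\bigr)^{1/p}\ls\varepsilon\,\E\|X\|+C\sigma_{p/\varepsilon}(X).
\end{equation}
In particular, the left-hand side is at most
$C'\bigl(\sigma_p(X)+\sqrt{\sigma_p(X)\,\E\|X\|}\,\bigr)$.
\end{theorem}

There is also a geometric version, which requires no symmetry. The
$L_p$-centroid body $Z_p(\mu)$ is the symmetric convex body with support function
$t\mapsto(\int|\langle t,x\rangle|^p\,d\mu(x))^{1/p}$.

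\begin{theorem}\label{geometric}
Let $\mu$ be a log-concave probability measure with a density on $\R^n$, and let
$p\gr1$. If $B$ is a compact convex set with $\mu(B)\gr e^{-p}$, then for every
integer $k\gr1$,
\begin{equation}
\mu\Bigl(\bigl(1+\tfrac1k\bigr)B+C\,Z_{kp}(\mu)\Bigr)\gr1-e^{-p},
\end{equation}
where $C>0$ is an absolute constant.
\end{theorem}

For convex sets, and up to the dilation by $1+1/k$, this is the concentration
inequality predicted in \cite{LW}. The stronger conjectures of that paper ask for
(\ref{two-sided1}) with $C\sigma_p(X)$ alone on the right, and for Theorem
\ref{geometric} for all Borel sets and without dilation. We do not prove these.

\medskip

The argument uses neither stochastic localization nor any of the recent theorems
quoted above. We write the mean of a norm as $\E\langle\theta,Y\rangle$, where
$\theta$ is a norming functional for $Y$. We then ask how much of this correlation
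survives if the mutual information of $\theta$ and $Y$ is restricted to be at most
$q$. When $q$ is of order $p$, the weak moment controls the answer. For larger $q$,
we compare two laws whose relative entropy with respect to $\mu$ is at most $p$. The
entropy form of the Brunn--Minkowski inequality shows that the increments in $q$
for one law are bounded by the increments for the other, and the resulting
inequalities telescope.

Several ingredients have been used elsewhere. Maximal correlations with a
prescribed law of the index go back to Fernique \cite{Fer}. Couplings under an
information constraint were studied by Bai, Wu and \"Ozg\"ur \cite{BWO}, and were
connected with minoration of Gaussian processes by Liu \cite{Liu}. Replacing a
hidden variable by a sample from its posterior distribution is a standard Bayesian
device, used for example in the proof of the spread lemma in \cite{MNSZ}. To our
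knowledge, the exchange inequality of Proposition \ref{exchange} is new.

The tools are collected in Section 2, and the three theorems are proved in Section
3. Section 4 contains consequences for convex bodies, a Dvoretzky-type theorem for
log-concave random matrices, and an extension to heavy-tailed convex measures.

\section{Tools from convexity and information theory}

\noindent{\bf 2.1. Notation and moments of seminorms}. The symbols $c,C,C'$ denote
positive absolute constants, not necessarily the same at each occurrence. We write
$a\simeq b$ if $ca\ls b\ls Ca$. For a real random variable $\xi$ we put
$\|\xi\|_{L_p}=(\E|\xi|^p)^{1/p}$. The support function of a bounded set $T$ is
$h_T(x)=\sup_{t\in T}\langle t,x\rangle$.

Linear images of log-concave vectors are log-concave. By Borell's lemma (see
\cite[Theorem 2.4.6]{BGVV}), there is an absolute constant $\alpha\gr1$ such that,
for every log-concave random vector $X$ and every seminorm $f$,
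\begin{equation}\label{borell}
\|f(X)\|_{L_q}\ls\alpha\,\frac qp\,\|f(X)\|_{L_p},\qquad q\gr p\gr1.
\end{equation}
In particular, $\sigma_q(X)\ls\alpha(q/p)\sigma_p(X)$. We fix this constant and set
$\beta:=2e\alpha$.

\medskip

\noindent{\bf 2.2. Relative entropy and mutual information}. For probability
measures $\nu\ll\mu$, the relative entropy is
$D(\nu|\mu)=\int\log\frac{d\nu}{d\mu}\,d\nu\gr0$. For every measurable $\varphi\gr0$
one has the Gibbs inequality
\begin{equation}\label{gibbs}
\int\varphi\,d\nu\ls D(\nu|\mu)+\log\int e^{\varphi}\,d\mu.
\end{equation}
If $\mu(A)>0$, the conditioned measure $\mu_A=\mu(\,\cdot\,\cap A)/\mu(A)$ satisfies
$D(\mu_A|\mu)=\log(1/\mu(A))$.

Let $\theta$ be a random variable with values in a finite set $T$, with
$\pi_t=\Prob(\theta=t)>0$ for all $t\in T$. Let $Y$ be a random vector with law
$\nu$, and let $\nu_t$ be the law of $Y$ given $\theta=t$. The mutual information of
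$\theta$ and $Y$ is $I(\theta;Y)=\sum_t\pi_tD(\nu_t|\nu)$. It vanishes for
independent variables and never exceeds $\log{\rm card}(T)$. Writing
$\frac{d\nu_t}{d\mu}=\frac{d\nu_t}{d\nu}\frac{d\nu}{d\mu}$, we see that
\begin{equation}\label{chain}
\sum_{t\in T}\pi_t\,D(\nu_t|\mu)=I(\theta;Y)+D(\nu|\mu).
\end{equation}
We also need the data processing inequality: if $\theta$ and $Y$ are conditionally
independent given $Z$, then $I(\theta;Y)\ls I(\theta;Z)$. These facts can be found
in \cite{PW}.

The first lemma says that a change of measure of entropy $r$ moves a linear
functional by no more than a multiple of its $r$-th moment.

\begin{lemma}\label{linear}
Let $X$ be log-concave with law $\mu$, and let $D(\nu|\mu)<\infty$. For all
$t\in\R^n$ and $r\gr1$,
\begin{equation}
\int|\langle t,x\rangle|\,d\nu(x)\ls\beta\,\|\langle t,X\rangle\|_{L_r}\Bigl(1+\frac{D(\nu|\mu)}{r}\Bigr).
\end{equation}
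\end{lemma}

\noindent{\it Proof.} Put $\xi=|\langle t,X\rangle|$. We may assume that
$s:=\|\xi\|_{L_r}>0$, and we set $\lambda=r/(\beta s)$. By (\ref{borell}) and
H\"older's inequality, $\|\xi\|_{L_j}\ls\alpha s\max\{1,j/r\}$ for every integer
$j\gr1$. Since $j^j\ls e^jj!$,
\begin{equation}
\frac{\lambda^j\,\E\xi^j}{j!}\ls\frac1{j!}\Bigl(\frac{\max\{r,j\}}{2e}\Bigr)^j
\ls\frac{1}{j!}\Bigl(\frac r{2e}\Bigr)^j+2^{-j}.
\end{equation}
Summing over $j$ gives $\E e^{\lambda\xi}\ls e^{r/(2e)}+1\ls e^r$. Now apply
(\ref{gibbs}) with $\varphi(x)=\lambda|\langle t,x\rangle|$. $\hfill\Box$

\medskip

\noindent{\bf 2.3. The Brunn--Minkowski inequality in entropy form}. Apart from
(\ref{borell}), log-concavity enters the proofs in Section 3 only through McCann's
displacement convexity theorem \cite{McC}; see also \cite[Section 9.4]{AGS}. We
state the case that we need.

\begin{lemma}[McCann]\label{midpoint}
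Let $\mu$ be a log-concave probability measure on $\R^n$, and let $\rho,\rho'$ be
probability measures with bounded densities with respect to $\mu$. There is a pair
$(Y,Y')$, with marginal laws $\rho$ and $\rho'$, such that the law $m$ of $(Y+Y')/2$
satisfies
\begin{equation}
D(m|\mu)\ls\tfrac12D(\rho|\mu)+\tfrac12D(\rho'|\mu).
\end{equation}
\end{lemma}

Let us recall the reason. After restricting to the affine hull of its support, we
may write $d\mu=e^{-\psi}dx$ with $\psi$ convex. Then $D(\rho|\mu)$ equals
$\int\psi\,d\rho$ minus the differential entropy of $\rho$. Both $\rho$ and $\rho'$
have finite second moments, and we take $Y'=\nabla\phi(Y)$, where $\nabla\phi$ is the
Brenier map between them. The term involving $\psi$ is handled by convexity. The
entropy term is handled by the change of variables formula and the inequality
$\det\frac{I+H}2\gr\sqrt{\det H}$ for the positive semidefinite matrix
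$H=\nabla^2\phi$.

\section{Proof of the comparison of weak and strong moments}

The proof has three steps. We (i) introduce the largest correlation that can be
achieved with a given amount of information, (ii) prove an exchange inequality
between two such functions, and (iii) sum this inequality along an arithmetic
progression. The theorems then follow by conditioning $\mu$ on suitable sets.

In 3.1--3.3 we fix a log-concave random vector $X$ with law $\mu$, a finite set
$T\subset\R^n$, and a probability measure $\pi$ on $T$ with all $\pi_t>0$. We write
\begin{equation}
s_r:=\max_{t\in T}\|\langle t,X\rangle\|_{L_r},\qquad r\gr1.
\end{equation}
For $p\gr1$, let ${\cal M}_p$ be the class of probability measures $\nu$ that have a
bounded density with respect to $\mu$ and satisfy $D(\nu|\mu)\ls p$. This class
contains $\mu$, and it contains $\mu_A$ whenever $\mu(A)\gr e^{-p}$.

\medskip

\noindent{\bf 3.1. Correlation under an information constraint}. For
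$\nu\in{\cal M}_p$ and $q\gr0$, define
\begin{equation}
V_\nu(q):=\sup\bigl\{\E\langle\theta,Y\rangle:\ \theta\sim\pi,\ Y\sim\nu,\ I(\theta;Y)\ls q\bigr\}.
\end{equation}
The supremum is over all joint distributions with the indicated marginals, and the
independent one is always admissible. Let $w(\pi,\nu)$ be the same supremum without
the constraint on $I(\theta;Y)$. The function $V_\nu$ is non-decreasing, and
$V_\nu(q)=w(\pi,\nu)$ for $q\gr\log{\rm card}(T)$.

\begin{lemma}\label{low}
If $\nu\in{\cal M}_p$, $q\gr0$ and $r\gr1$, then
\begin{equation}
|V_\nu(q)|\ls\beta s_r\Bigl(1+\frac{p+q}{r}\Bigr).
\end{equation}
\end{lemma}

\noindent{\it Proof.} Let $(\theta,Y)$ be admissible, with conditional laws $\nu_t$.
By Lemma \ref{linear},
\begin{equation}
|\E\langle\theta,Y\rangle|\ls\sum_t\pi_t\int|\langle t,y\rangle|\,d\nu_t(y)
\ls\beta s_r\Bigl(1+\frac1r\sum_t\pi_tD(\nu_t|\mu)\Bigr).
\end{equation}
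By (\ref{chain}), the last sum is at most $p+q$. $\hfill\Box$

\medskip

\noindent{\bf 3.2. The exchange inequality}. The next proposition is the main step.

\begin{proposition}\label{exchange}
Let $\nu,\nu'\in{\cal M}_p$ and $a,b\gr0$. Then
\begin{equation}\label{exchange1}
V_\nu(a)+V_{\nu'}(b)\ls V_\nu\Bigl(\frac{a+b}2+p\Bigr)+V_{\nu'}\Bigl(\frac{a+b}2+p\Bigr).
\end{equation}
\end{proposition}

\noindent{\it Proof.} Put $q=\frac{a+b}2+p$. Take a joint distribution that is
admissible for $V_\nu(a)$ and one that is admissible for $V_{\nu'}(b)$. Denote their
conditional laws given $\theta=t$ by $\nu_t$ and $\nu'_t$. Since
$\nu_t\ls\nu/\pi_t$ and $\nu'_t\ls\nu'/\pi_t$, these measures have bounded densities
with respect to $\mu$. By (\ref{chain}),
\begin{equation}\label{costs}
\sum_t\pi_tD(\nu_t|\mu)\ls a+p,\qquad\sum_t\pi_tD(\nu'_t|\mu)\ls b+p.
\end{equation}

We construct a triple $(\theta,Y,Y')$ as follows. First choose $\theta$ according to
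$\pi$. Given $\theta=t$, let $(Y,Y')$ be the pair that Lemma \ref{midpoint} provides
for $\nu_t$ and $\nu'_t$. Then $(\theta,Y)$ and $(\theta,Y')$ have the two joint
distributions we started from. Set $Z=(Y+Y')/2$, and let $m_t$ be the law of $Z$
given $\theta=t$. Applying (\ref{chain}) to $(\theta,Z)$, and then Lemma
\ref{midpoint} and (\ref{costs}), we obtain
\begin{equation}\label{infoZ}
I(\theta;Z)\ls\sum_t\pi_tD(m_t|\mu)\ls\frac{a+p}2+\frac{b+p}2=q.
\end{equation}

Now let $\tilde\theta$ be drawn from the conditional distribution of $\theta$ given
$Z$, conditionally independently of $(\theta,Y,Y')$ given $Z$. The pair
$(\tilde\theta,Z)$ has the same law as $(\theta,Z)$. In particular,
$\tilde\theta\sim\pi$ and $\E\langle\tilde\theta,Z\rangle=\E\langle\theta,Z\rangle$,
that is,
\begin{equation}\label{same}
\E\langle\theta,Y\rangle+\E\langle\theta,Y'\rangle
=\E\langle\tilde\theta,Y\rangle+\E\langle\tilde\theta,Y'\rangle.
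\end{equation}
By data processing and (\ref{infoZ}), both $I(\tilde\theta;Y)$ and
$I(\tilde\theta;Y')$ are at most $I(\tilde\theta;Z)=I(\theta;Z)\ls q$. Therefore the
right-hand side of (\ref{same}) is at most $V_\nu(q)+V_{\nu'}(q)$. Taking the
supremum over the two initial joint distributions gives (\ref{exchange1}).
$\hfill\Box$

\begin{remark}\rm
It is essential to allow $b>0$. With $b=0$, inequality (\ref{exchange1}) only says
that halving the available information lowers $V_\nu$ by at most
$w(\pi,\nu')-V_{\nu'}(0)$. Iterating that bound would lose a factor equal to the
number of halvings. With $b$ close to $a$, the loss is an increment of $V_{\nu'}$,
and increments can be summed.
\end{remark}

\noindent{\bf 3.3. Summing the increments}. We can now compare any two measures in
${\cal M}_p$.

\begin{proposition}\label{comparison}
Let $\nu,\nu'\in{\cal M}_p$. For every integer $k\gr1$,
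\begin{equation}\label{comparison1}
w(\pi,\nu)\ls\Bigl(1+\frac1k\Bigr)w(\pi,\nu')+10\beta\,s_{kp}.
\end{equation}
\end{proposition}

\noindent{\it Proof.} For integers $j\gr0$, put $u_j=V_\nu(2pj)$ and
$v_j=V_{\nu'}(2pj)$. These sequences are non-decreasing, and they are eventually
equal to $u:=w(\pi,\nu)$ and $v:=w(\pi,\nu')$ respectively. Apply Proposition
\ref{exchange} with $a=2p(j+2k+1)$ and $b=2pj$. Since $\frac{a+b}2+p=2p(j+k+1)$, we
get
\begin{equation}
u_{j+2k+1}-u_{j+k+1}\ls v_{j+k+1}-v_j,\qquad j\gr0.
\end{equation}
Only finitely many of these differences are non-zero. Summing over $j\gr0$ gives
\begin{equation}
\sum_{i=k+1}^{2k}(u-u_i)\ls\sum_{i=0}^{k}(v-v_i).
\end{equation}
By monotonicity, $k(u-u_{2k})\ls(k+1)(v-v_0)$, or equivalently
\begin{equation}\label{summed}
u\ls\Bigl(1+\frac1k\Bigr)(v-v_0)+u_{2k}.
\end{equation}
Lemma \ref{low} with $q=4kp$ and $r=kp$ gives $u_{2k}\ls6\beta s_{kp}$. With $q=0$ and
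$r=p$, it gives $|v_0|\ls2\beta s_p\ls2\beta s_{kp}$. Inserting these bounds in
(\ref{summed}) proves (\ref{comparison1}). $\hfill\Box$

\medskip

\noindent{\bf 3.4. Proofs of the theorems}. We first record the deviation inequality
behind Theorems \ref{main} and \ref{two-sided}.

\begin{proposition}\label{tails}
Let $X$ be a log-concave random vector in $\R^n$ and let $\|\cdot\|$ be a norm. For
every $p\gr1$ and every integer $k\gr1$,
\begin{equation}\label{tails1}
\Prob\Bigl(\bigl|\,\|X\|-\E\|X\|\,\bigr|>\frac{\E\|X\|}k+10\beta\,\sigma_{kp}(X)\Bigr)\ls2e^{-p}.
\end{equation}
\end{proposition}

\noindent{\it Proof.} We claim that for all $\nu,\nu'\in{\cal M}_p$,
\begin{equation}\label{norms}
\int\|x\|\,d\nu(x)\ls\Bigl(1+\frac1k\Bigr)\int\|x\|\,d\nu'(x)+10\beta\,\sigma_{kp}(X).
\end{equation}
Let $S$ be a finite subset of the dual unit ball with $0\in S$. Let $Y\sim\nu$, and
let $\theta$ be the first element of $S$, in some fixed order, for which
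$\langle\theta,Y\rangle=h_S(Y)$. Denote the law of $\theta$ by $\pi$ and its support
by $T$. Then
\begin{equation}
w(\pi,\nu)\gr\int h_S\,d\nu,\qquad w(\pi,\nu')\ls\int\|x\|\,d\nu'(x),\qquad
s_{kp}\ls\sigma_{kp}(X).
\end{equation}
Proposition \ref{comparison} therefore bounds $\int h_S\,d\nu$ by the right-hand side
of (\ref{norms}). Letting $S$ increase to a dense subset of the dual ball, we obtain
(\ref{norms}) by monotone convergence.

Write $M=\E\|X\|$ and $\delta=M/k+10\beta\sigma_{kp}(X)$. Suppose that
$A=\{\|x\|>M+\delta\}$ has measure at least $e^{-p}$. Then (\ref{norms}) with
$\nu=\mu_A$ and $\nu'=\mu$ gives $\int\|x\|\,d\mu_A\ls M+\delta$, which contradicts the
definition of $A$. Next, suppose that $A'=\{\|x\|<M-\delta\}$ has measure at least
$e^{-p}$. Then (\ref{norms}) with $\nu=\mu$ and $\nu'=\mu_{A'}$ gives
\begin{equation}
M<\Bigl(1+\frac1k\Bigr)(M-\delta)+10\beta\sigma_{kp}(X)=M-\frac\delta k,
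\end{equation}
which is also impossible. Hence both sets have measure less than $e^{-p}$.
$\hfill\Box$

\medskip

\noindent{\it Proof of Theorems \ref{main} and \ref{two-sided}.} We may assume that
$X$ is not identically zero. Let $k=\lceil1/\varepsilon\rceil$ and $M=\E\|X\|$, and put
\begin{equation}
W=\frac{\bigl(\bigl|\,\|X\|-M\bigr|-M/k\bigr)_+}{10\alpha\beta\,\sigma_{kp}(X)}.
\end{equation}
For $y\gr1$ we have $\sigma_{kpy}(X)\ls\alpha y\,\sigma_{kp}(X)$. Applying
(\ref{tails1}) with $py$ in place of $p$, we get $\Prob(W>y)\ls2e^{-py}$. Since
$y^{p-1}\ls e^{(y-1)(p-1)}$,
\begin{equation}
\E W^p\ls1+2p\int_1^\infty y^{p-1}e^{-py}\,dy\ls1+2pe^{-p}\ls2.
\end{equation}
Thus the left-hand side of (\ref{two-sided1}) is at most
$M/k+20\alpha\beta\sigma_{kp}(X)$. We have $1/k\ls\varepsilon$ and $k\ls2/\varepsilon$, so
(\ref{two-sided1}) follows from (\ref{borell}).

By (\ref{borell}) again, $\sigma_{p/\varepsilon}(X)\ls\alpha\sigma_p(X)/\varepsilon$. The
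triangle inequality in $L_p$ now gives Theorem \ref{main}. The choice
$\varepsilon=\min\{1,\sqrt{\sigma_p(X)/M}\}$ gives the last assertion of Theorem
\ref{two-sided}. $\hfill\Box$

\medskip

\noindent{\it Proof of Theorem \ref{geometric}.} Let
$L=(1+\frac1k)B+10\beta Z_{kp}(\mu)$, a compact convex set. Let $S$ be a countable
dense subset of $\{t:\|\langle t,X\rangle\|_{L_{kp}}=1\}$. For $t\in S$,
\begin{equation}
h_L(t)=\Bigl(1+\frac1k\Bigr)h_B(t)+10\beta,
\end{equation}
and $\R^n\setminus L$ is the union of the open half-spaces
$H_t=\{y:\langle t,y\rangle>h_L(t)\}$, $t\in S$.

Suppose that $\mu(\R^n\setminus L)>e^{-p}$. Then the union $A$ of finitely many of these
half-spaces has measure at least $e^{-p}$. Let $Y\sim\mu_A$, and let $\theta$ be the
first of the finitely many indices for which $Y\in H_\theta$. If $\pi$ is the law of
$\theta$, then
\begin{equation}
w(\pi,\mu_A)\gr\E\langle\theta,Y\rangle>\Bigl(1+\frac1k\Bigr)\E h_B(\theta)+10\beta.
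\end{equation}
On the other hand, $\mu_B$ is supported on $B$, so $w(\pi,\mu_B)\ls\E h_B(\theta)$.
Since $\mu_A,\mu_B\in{\cal M}_p$ and $s_{kp}=1$, this contradicts Proposition
\ref{comparison}. $\hfill\Box$

\section{Convex bodies, random embeddings and convex measures}

\noindent{\bf 4.1. The parameters $I_p(K,B)$}. Let $K$ be a convex body of volume $1$,
and let $Z_p(K)$ be the centroid body of the uniform measure on $K$. For a symmetric
convex body $B$, put
\begin{equation}
R_p(K,B)=\min\{r>0:Z_p(K)\subseteq rB\}.
\end{equation}
This is the weak $p$-th moment of the uniform measure with respect to $\|\cdot\|_B$.

\begin{corollary}\label{bodies}
For all such $K$ and $B$, and every $p\gr1$,
\begin{equation}
I_p(K,B)\simeq I_1(K,B)+R_p(K,B).
\end{equation}
Moreover, if $R_p(K,B)\ls cI_1(K,B)$, then
\begin{equation}
\bigl|\bigl\{x\in K:\tfrac12I_1(K,B)\ls\|x\|_B\ls\tfrac32I_1(K,B)\bigr\}\bigr|\gr1-2e^{-p}.
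\end{equation}
\end{corollary}

\noindent{\it Proof.} The first assertion is Theorem \ref{main} with $\varepsilon=1$,
together with the trivial reverse bound. For the second, use (\ref{tails1}) with
$k=4$ and take $c=1/(160\alpha\beta)$. $\hfill\Box$

\begin{remark}\rm
Let $X$ be log-concave, centered, with identity covariance matrix.

\smallskip

\noindent(i) For the Euclidean norm we have $\sigma_p(X)\ls Cp$. Theorem \ref{main} then
contains the inequality of Paouris, and Theorem \ref{two-sided} gives
${\rm Var}\|X\|_2\ls C\sqrt n$. This variance bound is due to Lee and Vempala \cite{LV}
and has since been superseded. Section 3 gives a short proof of it that avoids
stochastic localization.

\smallskip

\noindent(ii) For $1\ls m\ls n$, let $\|x\|_{(m)}$ be the Euclidean norm of the $m$
largest coordinates of $x$ in absolute value. For every $s>0$ we have
$\|x\|_{(m)}^2\ls ms^2+\sum_i(x_i^2-s^2)_+$. The coordinates of $X$ have exponential
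tails, so the choice $s=C\log(en/m)$ shows that $\E\|X\|_{(m)}\ls C\sqrt m\log(en/m)$.
By (\ref{tails1}), with probability at least $1-2e^{-p}$,
\begin{equation}
\|X\|_{(m)}\ls C\Bigl(\sqrt m\,\log\frac{en}m+\sup_{\|t\|_2\ls1}\|\langle t,X\rangle\|_{L_p}\Bigr).
\end{equation}
An estimate of this type, with an additional logarithmic loss, was obtained in
\cite{ALLPT}.
\end{remark}

\noindent{\bf 4.2. A Dvoretzky-type theorem}. Because (\ref{tails1}) is two-sided, it
can replace Gaussian concentration in Milman's proof of Dvoretzky's theorem. No
independence of the entries is needed.

\begin{corollary}\label{dvoretzky}
Let $A$ be a random $n\times d$ matrix whose entries form a log-concave vector in
$\R^{nd}$. Let $\|\cdot\|$ be a norm on $\R^n$ such that $N(x):=\E\|Ax\|>0$ for all
$x\ne0$. Let $0<\varepsilon\ls1/10$ and $q=(d/\varepsilon)\log(3e/\varepsilon)$. Assume
that
\begin{equation}
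\sigma_q(Ax)\ls c\,\varepsilon N(x)\qquad\text{for all }x\in\R^d,
\end{equation}
where $c>0$ is a suitable absolute constant. Then, with probability at least
$1-2e^{-d}$,
\begin{equation}
(1-4\varepsilon)N(x)\ls\|Ax\|\ls(1+4\varepsilon)N(x)\qquad\text{for all }x\in\R^d.
\end{equation}
\end{corollary}

\noindent{\it Proof.} The unit sphere of the norm $N$ has an $\varepsilon$-net with at
most $(3/\varepsilon)^d$ points. For each point $x$ of the net, apply (\ref{tails1}) to the
log-concave vector $Ax$, with $p=d\log(3e/\varepsilon)$ and $k=\lceil1/\varepsilon\rceil$.
Since $kp\ls2q$, we have $10\beta\sigma_{kp}(Ax)\ls\varepsilon$ when
$c=1/(20\alpha\beta)$. Hence, with probability at least $1-2e^{-d}$, we have
$\bigl|\|Ax\|-1\bigr|\ls2\varepsilon$ on the whole net.

On this event, the maximum $b$ of $\|Ax\|$ on the sphere satisfies
$b\ls1+2\varepsilon+\varepsilon b$. The minimum is at least
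$1-2\varepsilon-\varepsilon b$. Since $\varepsilon\ls1/10$, the result follows.
$\hfill\Box$

\medskip

\noindent{\bf 4.3. Convex measures}. The $(-1/r)$-concave probability measures with a
density on $\R^n$ are those whose density has the form $g^{-(n+r)}$, where
$g:\R^n\to(0,\infty]$ is convex. They may have polynomial tails. For the Euclidean
norm, (\ref{WS}) was extended to this class in \cite{AGLLOPT}. Theorem \ref{main}
gives an extension for all norms.

\begin{theorem}\label{convex-measures}
Let $r\gr4$, and let $X$ have density $g^{-(n+r)}$ with $g$ as above. Then
{\rm(\ref{WS})} holds, with an absolute constant, for every norm and every
$1\ls p\ls r/4$.
\end{theorem}

\noindent{\it Proof.} Let $(Y,S)$ have density proportional to $s^{r-1}e^{-sg(y/s)}$ on
$\R^n\times(0,\infty)$. The function $sg(y/s)$ is convex, so $(Y,S)$ is log-concave. The
substitution $y=sx$ shows that this density is integrable and that $Y/S$ has the law of
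$X$. We may thus assume that $Y=SX$.

By Pr\'ekopa's theorem, $S$ has density $s^{r-1}\varphi(s)$ with $\varphi$ log-concave. A
theorem of Borell \cite{Bor} states that, for such $\varphi$, the function
$u\mapsto\Gamma(u)^{-1}\int_0^\infty s^{u-1}\varphi(s)\,ds$ is log-concave on
$(0,\infty)$. Comparing with its values at $r$ and $r+1$, we get
\begin{equation}
\E S^u\ls\frac{\Gamma(r+u)}{\Gamma(r)}\Bigl(\frac{\E S}r\Bigr)^u
\qquad\text{for }u\gr1\text{ and for }-r<u\ls0.
\end{equation}
We have $\log(x/2)\ls\Gamma'(x)/\Gamma(x)\ls\log x$ for $x\gr2$. Taking $u=p$ and
$u=-2p$, we obtain
\begin{equation}\label{S}
\|S\|_{L_p}\ls2\,\E S,\qquad\|S^{-1}\|_{L_{2p}}\ls\frac4{\E S}.
\end{equation}

For any seminorm $f$, H\"older's inequality and (\ref{borell}) give
$\|f(Y)\|_{L_1}\ls4\alpha^2\|f(Y)\|_{L_{1/2}}$. Consequently
$\|f(Y)\|_{L_{2p}}\ls C\|f(Y)\|_{L_{p/2}}$ for all $p\gr1$. Since $f(Y)=Sf(X)$, the
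Cauchy--Schwarz inequality and (\ref{S}) yield
\begin{equation}
\E\|Y\|\ls C\,\E S\;\E\|X\|,\qquad\sigma_{2p}(Y)\ls C\,\E S\;\sigma_p(X).
\end{equation}
Finally,
\begin{equation}
\bigl(\E\|X\|^p\bigr)^{1/p}\ls\|S^{-1}\|_{L_{2p}}\bigl(\E\|Y\|^{2p}\bigr)^{1/(2p)}.
\end{equation}
It remains to apply Theorem \ref{main} to $Y$ and to use (\ref{S}). $\hfill\Box$

\end{document}
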